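\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ket}[1]{\left|#1\right\rangle}
\newcommand{\bra}[1]{\left\langle#1\right|}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\est}{\operatorname{est}}
\newcommand{\cand}{\operatorname{cand}}

\title{Dyadic Catalysts, Toffoli Gates and Rotations\\ in Iterated-Logarithmic $T$-Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $T$-depth of a quantum circuit is its number of layers of non-Clifford gates. It governs the running time of a fault-tolerant computation when qubits are plentiful.

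We show that the Toffoli gate with $n$ controls has an exact Clifford+$T$ circuit of $T$-depth $O(\log^*n)$ and size $O(n)$. The circuit is unitary, and its ancillas start and end in $\ket0$. The best known $T$-depth was $\lceil\log_2n\rceil$, which had been put forward as optimal. We reach $T$-depth $O(\log^*n)$ for addition and multiplication too, with polynomial size, and for every Boolean function, with exponential size.

The proof adapts the catalytic embedding that relates the dyadic fragments of Sum-Over-Paths. Its catalysts cannot be prepared exactly, but many of them can be made to agree on one unknown Galois conjugate, and this is enough.

We then approximate any one-qubit gate to error $\eps$ in $T$-depth $O(\log^*(1/\eps))$ with $O(\log(1/\eps))$ gates, improving on $T$-depth $O(\log\log(1/\eps))$. For a whole circuit the iterated logarithm is paid only once. This answers questions of Parham and of Kim up to an additive $\log^*$ term. Whether that term can be removed remains open.
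\end{abstract}

\section{Introduction}

Fault-tolerant architectures treat the gates of the Clifford+$T$ set very unequally. Given enough qubits, the Clifford gates can be parallelised, and the running time becomes proportional to the number of layers of $T$ gates, called the $T$-depth \cite{Fow12,Sel13}. How far ancillas can lower it is unknown even for two of the most common subroutines.

The first is the Toffoli gate with $n$ controls, which a balanced tree computes in $T$-depth $O(\log n)$. A layer of ordinary Toffoli gates at most doubles the algebraic degree, so no circuit of NOT, CNOT and Toffoli gates has fewer than $\log n$ such layers. Dutta, Basu Bhaumik, Chattopadhyay and Maitra \cite{DBCM25} reach $T$-depth $\lceil\log k\rceil$ for every Boolean function of degree $k$, and present this value as optimal. If an error $\eps$ is allowed, a random choice of circuit reduces the number of controls to $O(\log(1/\eps))$ \cite{GKZ25}, and the tree then has depth $O(\log\log(1/\eps))$. The least $T$-depth of symmetric functions is raised as an open problem in \cite{ZYNZ26}.

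The second is the one-qubit rotation. Ancilla-free synthesis uses $\Theta(\log(1/\eps))$ consecutive $T$ gates \cite{RS16}. Kitaev, Shen and Vyalyi \cite[\S13]{KSV02} lowered the depth to a polynomial in $\log\log(1/\eps)$. The best bound we know of is the recent $O(\log\log(1/\eps))$ of Vasconcelos \cite{Vas26}, who also obtains constant depth when wide Toffoli gates are taken as primitives.

Conversely, wide Toffoli gates have constant depth when arbitrary rotations and fan-out are primitives, as shown by Takahashi and Tani \cite{TT16} after H{\o}yer and \v Spalek \cite{HS05}. Each of the two subroutines is thus easy given the other. Parham \cite[Open Problem~1]{Par25} asked whether layers of $T$ gates are as good as layers of arbitrary gates, up to a constant factor. Kim \cite{Kim25} showed that they are if a suitable \emph{catalyst} state is supplied for free (see also \cite{KL25,XW26}), and left open the case of clean ancillas. The difficulty is then to prepare the catalyst in small $T$-depth.

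Our starting point comes from another subject. To prove completeness of Sum-Over-Paths in the dyadic fragments, Vilmart \cite[\S6]{Vil24} removes a root of unity from a term by replacing it with a matrix acting on an extra wire. Feeding an eigenvector of the matrix to that wire gives the term back. This is a catalytic embedding in the sense of \cite{ACG23}. The other eigenvectors give the Galois conjugates of the term, so if the map we want is its own conjugate, it does not matter which one is supplied. In \cite{Vil24} all gates share one wire, and therefore run one after the other. To run them in parallel we need one wire per gate, and all the wires must carry the \emph{same} conjugate.

\medskip\noindent
\textbf{Contributions.~}
We show how to synchronise these wires exactly, by measuring the ratio of the conjugates along the edges of a binary tree. This needs arithmetic on $(\log n)^{O(1)}$ bits only, and it yields a catalyst that computes on $n$ bits in constant $T$-depth. A constant number of additional layers therefore gains an exponential. We obtain the following, with unitary circuits and clean ancillas.
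\begin{itemize}
\item The Toffoli gate with $n$ controls has an exact circuit of $T$-depth $O(\log^*n)$ and size $O(n)$ (Theorem~\ref{thm:toffoli}), and every Boolean function of $n$ bits has an exact circuit of $T$-depth $O(\log^*n)$ (Corollary~\ref{cor:boolean}). So logarithmic $T$-depth is not necessary, and the optimality stated in \cite{DBCM25} does not extend to general Clifford+$T$ circuits.
\item Every one-qubit gate is approximated to error $\eps$ in $T$-depth $O(\log^*(1/\eps))$ and size $O(\log(1/\eps))$ (Theorem~\ref{thm:rotation}).
\item A circuit of size $s$ with $D$ layers of arbitrary gates, between which any Clifford circuits are allowed, is approximated in $T$-depth $O(D+\log^*(s/\eps))$ (Theorem~\ref{thm:compile}).
\end{itemize}
We do not reach constant $T$-depth, and we prove no lower bound. The questions of Parham and Kim are answered here only up to the additive $\log^*$ term.

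\medskip\noindent
\textbf{Structure of the paper.~}
Section~\ref{sec:model} sets up the circuit model. Section~\ref{sec:phases} describes the embedding of dyadic phases, and recalls how these phases compute Hamming weights. The synchronisation is the subject of Section~\ref{sec:sync}. We derive the exact circuits in Section~\ref{sec:exact} and the approximate ones in Section~\ref{sec:approx}.

\section{Circuits and their Costs}
\label{sec:model}

\subsection{The Model}

Logarithms are in base $2$, and $\log^*x$ is the number of times $\log$ must be applied to $x$ to get a value at most $1$. Unless stated otherwise, the constants hidden in $O(\cdot)$ are absolute. We write $[\mathcal P]\in\{0,1\}$ for the truth value of $\mathcal P$, and we always assume $0<\eps\leq1/2$.

\begin{defi}
A Clifford circuit is made of gates $H$, $S$ and CNOT on arbitrary qubits. A Clifford+$T$ circuit has \emph{$T$-depth} at most $d$ if it consists of Clifford circuits separated by $d$ layers, each made of $T$ gates on distinct qubits. Its \emph{size} is its number of gates plus its number of qubits. A circuit $C$ \emph{$\eps$-implements} a unitary $U$ if
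\[\big\|\,C(\ket\psi\ket{0\cdots0})-(U\ket\psi)\ket{0\cdots0}\big\|\leq\eps\]
for all unit vectors $\ket\psi$. It \emph{implements} $U$ if this holds with error $0$.
\end{defi}

The Toffoli gate with two controls has a fixed Clifford+$T$ circuit. A layer of such gates, or of controlled swaps, hence has constant $T$-depth. Copying a bit with CNOT gates costs no $T$-depth, so gates that merely share a control can be put in the same layer.

\subsection{Weight Gates}

Most of our circuits are first written with the following gates.

\begin{defi}
For $0\leq g\leq k$, the \emph{weight gate} of \emph{arity} $k$ is
\[W_{k,g}:\ket{x,z}\mapsto\ket{x,\,z\oplus[\,|x|=g\,]},\qquad x\in\{0,1\}^k,\ z\in\{0,1\},\]
where $|x|$ is the Hamming weight. A \emph{$W$-circuit} with $R$ \emph{rounds} consists of Clifford circuits separated by $R$ layers of weight gates on disjoint qubits. Its arity is the largest arity of these gates. In its size, a weight gate counts for its arity.
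\end{defi}

The Toffoli gate with $k$ controls is $W_{k,k}$. By a threshold circuit we mean a classical circuit of NOT gates and of AND, OR and majority gates of unbounded fan-in.

\begin{lem}
\label{lem:threshold}
Let $f$ be computed by a threshold circuit of depth $D$ with $s$ wires, inputs and outputs included. Then $\ket{x,z}\mapsto\ket{x,z\oplus f(x)}$ is implemented by a $W$-circuit with $2D$ rounds, arity at most $s$ and size $O(s^2)$. If $f$ is a bijection and $f^{-1}$ also has such a circuit, the same holds for $\ket x\mapsto\ket{f(x)}$, with $4D$ rounds.
\end{lem}

\begin{proof}
A symmetric function of $k$ bits is the XOR of at most $k+1$ tests $[\,|x|=g\,]$, which we run in parallel on copies of $x$. We compute the circuit layer by layer, copy the output, and uncompute. For the second claim, use $\ket{x,0}\mapsto\ket{x,f(x)}\mapsto\ket{0,f(x)}$ and swap the registers.
\end{proof}

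Given a parameter $K$, we call a unitary \emph{$K$-cheap} if it is implemented by a $W$-circuit with $O(1)$ rounds and size $K^{O(1)}$. Its arity is then $K^{O(1)}$ too. We use this word for finitely many families of unitaries, so the constants can be chosen once for all.

Comparison of two $k$-bit integers, and the sum and the product of $k$ integers of $k$ bits, have threshold circuits of constant depth and size $k^{O(1)}$ \cite{CSV84,HAB02}. So does inversion of an odd $u$ modulo $2^k$, since $u^{-1}\equiv\sum_{j<k}(1-u)^j$. By Lemma~\ref{lem:threshold}, any fixed composition of these operations on $K^{O(1)}$ bits is $K$-cheap.

\subsection{Catalytic Implementations}

We separate the part of a circuit that does not depend on the input.

\begin{defi}
A \emph{catalytic implementation} of $U$ is a pair $(P,C)$ of Clifford+$T$ circuits, with $P$ acting on a work register only, such that
\[C\big(\ket\psi\otimes P\ket{0\cdots0}\big)=(U\ket\psi)\otimes P\ket{0\cdots0}\qquad\text{for all }\ket\psi.\]
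Its \emph{offline depth} is the $T$-depth of $P$, its \emph{online depth} is that of $C$, and its size is the sum of their sizes.
\end{defi}

\begin{lem}
\label{lem:compose}
\begin{enumerate}
\item If $U$ has a catalytic implementation of offline depth $d$ and online depth $\delta$, then it is implemented in $T$-depth $2d+\delta$, with at most twice the size.
\item Suppose that each weight gate of a $W$-circuit with $R$ rounds has a catalytic implementation of offline depth at most $d$ and online depth at most $\delta$. Then the circuit has one of offline depth at most $d$ and online depth at most $R\delta$. Its size is at most that of the $W$-circuit plus the sizes of these implementations.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply $P$, then $C$, then $P^\dagger$. For (2), give each weight gate its own work register, and run all the circuits $P$ in parallel at the start.
\end{proof}

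The offline depth is not multiplied by $R$. This is what will make our induction additive.

\section{Dyadic Phases and their Conjugates}
\label{sec:phases}

In this section and the next, we fix $K\geq3$ and set
\[N:=2^K,\qquad\zeta:=e^{2i\pi/N},\qquad G:=\{t\in\Z_N\mid t\equiv1\bmod4\}.\]
The set $G$ is a group of order $N/4$ under multiplication. It is the Galois group of $\mathbb Q(\zeta)$ over $\mathbb Q(i)$, where $t$ acts by $\zeta\mapsto\zeta^t$. Elements of $\Z_N$ are stored on $K$ qubits. Elements of $G$ are stored by their $K-2$ upper bits, so that Hadamard gates prepare their uniform superposition.

\subsection{Removing the Phases}

Let $A$ be the shift $\ket y\mapsto\ket{y+1}$ on $\Z_N$. The Fourier state with \emph{label} $t\in\Z_N$ is
\[\ket{\phi_t}:=\frac1{\sqrt N}\sum_{y\in\Z_N}\zeta^{-ty}\ket y.\]
These states form an orthonormal basis, and $\ket{\phi_0}=H^{\otimes K}\ket{0^K}$.

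\begin{lem}
\label{lem:fourier}
For $c,r,t,t'\in\Z_N$ and $u\in G$:
\begin{enumerate}
\item $A^c\ket{\phi_t}=\zeta^{tc}\ket{\phi_t}$;
\item $\ket y\mapsto\ket{uy}$ sends $\ket{\phi_t}$ to $\ket{\phi_{t/u}}$;
\item $\ket{y,y'}\mapsto\ket{y+ry',y'}$ sends $\ket{\phi_t}\ket{\phi_{t'}}$ to $\ket{\phi_t}\ket{\phi_{t'-rt}}$;
\item $\ket\chi:=|G|^{-1/2}\sum_{t\in G}\ket{\phi_t}$ is prepared by two Hadamard gates and powers of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The first three points are changes of variable in the sum over $y$. For the last one, $\sum_{t\in G}\zeta^{-ty}$ equals $|G|\,i^{-j}$ if $y=jN/4$, and $0$ if $N/4$ does not divide $y$. Hence $\ket\chi=\frac12\sum_{j=0}^3i^{-j}\ket{jN/4}$, which is $\frac12(\ket0-\ket1)(\ket0-i\ket1)\ket{0^{K-2}}$.
\end{proof}

\begin{defi}
A \emph{phase circuit} of level $K$ consists of Clifford circuits separated by layers of \emph{phase gates} $\CP_c:=\operatorname{diag}(1,1,1,\zeta^c)$, $c\in\Z_N$. Let $C$ be such a circuit, with $m$ phase gates.
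\begin{itemize}
\item Its \emph{conjugate} $C^{(t)}$ is obtained by replacing each $\CP_c$ with $\CP_{tc}$.
\item The circuit $C^\uparrow$ has $m$ new $K$-qubit registers, one for each phase gate. Each $\CP_c$ is replaced with $A^c$ on its own register, controlled by the two qubits of the gate.
\end{itemize}
We also define the state $\displaystyle\ket{\Cat_m}:=|G|^{-1/2}\sum_{t\in G}\ket{\phi_t}^{\otimes m}$.
\end{defi}

\begin{lem}
\label{lem:embed}
We have $C^\uparrow(\ket\psi\ket{\phi_t}^{\otimes m})=(C^{(t)}\ket\psi)\ket{\phi_t}^{\otimes m}$. In particular, if $C^{(t)}$ implements the same unitary $U$ for all $t\in G$, then
\[C^\uparrow\big(\ket\psi\ket{0\cdots0}\ket{\Cat_m}\big)=(U\ket\psi)\ket{0\cdots0}\ket{\Cat_m}.\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:fourier}(1) to each gate, then sum over $t$.
\end{proof}

\begin{rem}
On the span of $\ket{\phi_1}$ and $\ket{\phi_{1+N/2}}$, the shift $A$ is, in a suitable basis, the matrix $\left(\begin{smallmatrix}0&1\\\zeta^2&0\end{smallmatrix}\right)$ that stands for $\zeta$ in \cite{Vil24}. So $C^\uparrow$ performs the embeddings of all dyadic levels at once, with one wire per gate. For $K\geq4$, no Clifford+$T$ circuit prepares $\ket{\phi_1}$, as the ratio $\zeta$ of two of its amplitudes is not in $\mathbb Q(e^{i\pi/4})$. The state $\ket{\Cat_m}$ has no such obstruction.
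\end{rem}

\begin{exa}
The circuit $C=\CP_1\CP_{-1}$ is the identity, and so are its conjugates. If its two registers hold $\ket{\phi_t}$ and $\ket{\phi_{t'}}$, then $C^\uparrow$ acts as $\CP_{t-t'}$. Independent copies of $\ket\chi$ are therefore of no use: the labels have to agree.
\end{exa}

\subsection{Weight Gates from Phases}

The next construction is known. Its first part is the reduction of H{\o}yer and \v Spalek \cite{HS05}, and its second part is due to Takahashi and Tani \cite{TT16}. We check that it survives conjugation.

\begin{prop}
\label{prop:weight}
Let $0\leq g\leq n<N$.
\begin{enumerate}
\item There is a phase circuit $B$ of size $O(nK)$, with a single layer of $(n+1)K$ phase gates, such that $(B^{(t)})^\dagger\,W_{K,0}\,B^{(t)}$ implements $W_{n,g}$ for all $t\in G$.
\item There is a phase circuit $C$ of size $O(NK)$, with three layers and at most $N^2$ phase gates, such that $C^{(t)}$ implements $W_{n,g}$ for all $t\in G$.
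\end{enumerate}
\end{prop}

\begin{proof}
(1) The circuit $B$ acts on the controls $x_1,\dots,x_n$, an ancilla $x_0$ set to $1$, and ancillas $h_0,\dots,h_{K-1}$. It applies $H$ to each $h_j$. It then applies $\CP_{2^j}$ to $(h_j,x_l)$ for all $j$ and all $l\geq1$, and $\CP_{-2^jg}$ to $(h_j,x_0)$ for all $j$. It ends with $H$ on each $h_j$. With temporary copies of the qubits, the phase gates form one layer. On a basis state $\ket x$, the circuit $B^{(t)}$ leaves $h_j$ in the state
\[\tfrac{1+w_j}2\ket0+\tfrac{1-w_j}2\ket1,\qquad w_j=\zeta^{\,t\,2^j(|x|-g)}.\]
If $|x|=g$, the register $h$ is $\ket{0^K}$. Otherwise $|x|-g$ is $2^\nu$ times an odd number, with $\nu<K$. Since $t$ is odd, $w_{K-1-\nu}=-1$, and $h$ is orthogonal to $\ket{0^K}$. The gate $W_{K,0}$ from $h$ to the target $z$ hence flips $z$ exactly when $|x|=g$, without changing the rest of the state. Then $(B^{(t)})^\dagger$ restores the ancillas.

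(2) It remains to implement $W_{K,0}$. For $h\in\{0,1\}^K$,
\[\sum_{a\in\{0,1\}^K}(a\cdot h\bmod2)=\frac N2\,[h\neq0].\]
We compute these $N$ parities with CNOT gates, apply $\CP_1$ to each of them and a copy of $z$, and uncompute. In every conjugate this gives the phase $(-1)^{z[h\neq0]}$. Conjugating by $H$ on $z$ and then negating $z$ gives $W_{K,0}$. The total number of phase gates is $2(n+1)K+N\leq(2K+1)N\leq N^2$.
\end{proof}

\section{Synchronising the Catalysts}
\label{sec:sync}

Our goal in this section is to prepare $\ket{\Cat_m}$ exactly, in a constant number of rounds of arity $K^{O(1)}$. The label of a Fourier state can be estimated and then corrected, as in \cite[\S13]{KSV02}, but only with some error. An induction cannot afford this error, as the gates of one stage are used very many times in the next. We show that the \emph{ratio} of two labels, which is invariant under conjugation, can be found with no error at all.

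\subsection{Estimating a Label}

We start from Kitaev's phase estimation, in parallel form \cite{KSV02,CW00}. Let $L:=64K+1$.

\begin{lem}
\label{lem:estimate}
There is a $K$-cheap unitary $E$, made of $4KL$ Hadamard gates, gates $S^\dagger$ and a permutation of the basis states, such that for $t,u\in G$ and any state $\ket\eta$ of $2KL$ qubits,
\[E\ket{\phi_t}\ket u\ket\eta=\ket{\phi_t}\ket u\,E_{ut}\ket\eta,\]
where the unitary $E_{ut}$ depends only on the product $ut$. There is also a function $\est:\{0,1\}^{2KL}\to G$, with threshold circuits of constant depth and size $K^{O(1)}$, such that for each $t\in G$, the outcome $h$ of measuring $E_t\ket{0\cdots0}$ satisfies $\est(h)=t$ with probability at least $3/4$.
\end{lem}

\begin{proof}
Call the qubits $h_{j,q,l}$, with $0\leq j<K$, $q\in\{0,1\}$ and $1\leq l\leq L$. The unitary $E$ applies $H$ to all of them, adds $u\sum_{j,q,l}2^jh_{j,q,l}$ to the first register, applies $S^\dagger$ to those with $q=1$, and applies $H$ to all of them again. It is $K$-cheap, and it has the stated form by Lemma~\ref{lem:fourier}(1).

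Let $\theta_j:=2^jt/N$. The outcomes of $E_t\ket{0\cdots0}$ are independent. The bit $h_{j,q,l}$ is $0$ with probability $\frac12(1+\cos2\pi\theta_j)$ if $q=0$, and $\frac12(1+\sin2\pi\theta_j)$ if $q=1$. A majority vote over $l$ gives a guess for the sign of this cosine or sine. Call the vote \emph{bad} if the guess is wrong while the cosine or sine has absolute value at least $1/4$. By Hoeffding's inequality, one of the $2K$ votes is bad with probability at most $2Ke^{-L/32}\leq1/4$.

For $j<K$, let $\alpha_j\in\{\frac18,\frac38,\frac58,\frac78\}$ be such that $2\pi\alpha_j$ is the middle of the quadrant with the two guessed signs. Let $\alpha_K:=0$. Let $n_j$ be an integer nearest to $2\alpha_j-\alpha_{j+1}$, with a fixed rule for ties. We define
\[\est(h):=\sum_{j<K}2^{K-1-j}n_j\bmod N,\]
replacing this value by $1$ if it is not in $G$. This is a layer of majorities, a layer of functions of four bits, an iterated sum and a test on two bits.

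Suppose that no vote is bad. Since $\arcsin\frac14<\frac\pi{12}$, there are reals $\vartheta_j\equiv\theta_j\bmod1$ with $|\vartheta_j-\alpha_j|<\frac18+\frac1{24}=\frac16$. We may take $\vartheta_K=0$, as $\theta_K$ is an integer. Then $2\vartheta_j-\vartheta_{j+1}$ is an integer at distance less than $\frac12$ from $2\alpha_j-\alpha_{j+1}$, so it equals $n_j$. The sum telescopes to $N\vartheta_0$, which is $t$ modulo $N$.
\end{proof}

\subsection{Measuring a Ratio Exactly}

We follow the method of Mosca and Zalka \cite{MZ04}: make the success probability independent of the input, lower it to $1/4$, and amplify once. They lower it with a rotation by a special angle, which we do not have. We mix in a blind guess instead, in the spirit of the additive adjustment of \cite{JKNN12}.

\begin{prop}
\label{prop:ratio}
There is a $K$-cheap unitary that sends $\ket{\phi_t}\ket{\phi_{t'}}\ket{0\cdots0}$ to $\ket{\phi_t}\ket{\phi_{t'}}\ket{t'/t}$ for all $t,t'\in G$.
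\end{prop}

\begin{proof}
\emph{A candidate.} We prepare two registers $u,u'$ in the uniform superposition over $G$. We apply $E$ to $\ket{\phi_t}$, $u$ and fresh qubits $h$, and also to $\ket{\phi_{t'}}$, $u'$ and fresh qubits $h'$. Let
\[\tilde r:=\frac{u\,\est(h')}{u'\,\est(h)}\in G.\]
We have $\tilde r=t'/t$ if and only if $\est(h')/\est(h)=(u't')/(ut)$. The pair $(ut,u't')$ is uniform in $G^2$, and given this pair, the distribution of $(h,h')$ does not depend on anything else. So the probability $p$ that $\tilde r=t'/t$ is the same for all $t,t'\in G$. By Lemma~\ref{lem:estimate}, $p\geq9/16$.

\smallskip\noindent
\emph{A check.} Given $r\in\Z_N$ in a register, apply $\ket{y,y'}\mapsto\ket{y+ry',y'}$ to the two Fourier states, then $H^{\otimes K}$ to the second one. By Lemma~\ref{lem:fourier}(3), the second register is now $\ket{0^K}$ if $t'=rt$, and orthogonal to it otherwise. Flip a flag with $W_{K,0}$, and undo the two previous operations. This $K$-cheap check adds $[t'=rt]$ to the flag and leaves $\ket{\phi_t}\ket{\phi_{t'}}\ket r$ unchanged. It always rejects $r=0$.

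\smallskip\noindent
\emph{The number $p$ is dyadic.} Consider the experiment that prepares $\ket\chi\ket\chi$, computes the candidate $\tilde r$, and checks it. The states $\ket{\phi_t}\ket{\phi_{t'}}$ are orthogonal and are preserved by the experiment, so it accepts with probability $p$. It consists of permutations of basis states, powers of $S$, and $M$ Hadamard gates, where $K\leq M=O(K^2)$. Summing over paths, its amplitudes lie in $2^{-M/2}\Z[i]$. Hence $p\in2^{-M}\Z$.

\smallskip\noindent
\emph{Reaching probability $1/4$.} Define
\[\alpha:=\frac1N\left\lfloor\frac N{4p}\right\rfloor,\qquad\beta:=\frac N4\left(\frac14-\alpha p\right).\]
Both lie in $2^{-(M+2)}\Z$. We have $0\leq\alpha\leq\frac49$, and $0\leq\frac14-\alpha p<\frac1N$, so $0\leq\beta<\frac14$. We add two more registers in uniform superposition: a guess $\hat r\in G$, and an integer $w$ with $M+2$ bits. For a basis state $\omega=(u,u',h,h',\hat r,w)$, let
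\[\cand(\omega):=\begin{cases}\tilde r&\text{if }w<2^{M+2}\alpha,\\\hat r&\text{if }2^{M+2}\alpha\leq w<2^{M+2}(\alpha+\beta),\\0&\text{otherwise.}\end{cases}\]
Computing $\cand$ is $K$-cheap. Call $\omega$ \emph{good} if $\cand(\omega)=t'/t$. The guess $\hat r$ is right with probability $4/N$, so $\omega$ is good with probability exactly $\alpha p+4\beta/N=1/4$.

\smallskip\noindent
\emph{Amplification.} Let $V$ be the circuit that prepares the register $\omega$ from $\ket{0\cdots0}$, as above. Let $F$ compute $\cand(\omega)$, check it with the flag in $\ket-$, and uncompute it. Let $Z_0:=2\ket{0\cdots0}\!\bra{0\cdots0}-I$ on the register $\omega$. Up to a sign, $Z_0$ is a weight gate with target $\ket-$. All three are $K$-cheap. When the first two registers hold $\ket{\phi_t}\ket{\phi_{t'}}$, all three leave them unchanged and act as unitaries on $\omega$.

We have $\ket v:=V\ket{0\cdots0}=\frac12\ket{\mathrm{good}}+\frac{\sqrt3}2\ket{\mathrm{bad}}$, for unit vectors supported on the good and on the other $\omega$. Then $F\ket v=\ket v-\ket{\mathrm{good}}$, and as in \cite{BBHT98},
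\[VZ_0V^\dagger F\ket v=\big(2\ket v\!\bra v-I\big)\big(\ket v-\ket{\mathrm{good}}\big)=\ket{\mathrm{good}}.\]
On this state, $\cand(\omega)$ is $t'/t$ with certainty. We copy it to the output register, and run everything else backwards.
\end{proof}

\begin{rem}
The constant $p$ can be computed in time $N^{O(1)}$. There are $N/4$ labels and $N^2$ possible results for the votes, and each probability is a product of binomial sums in $\mathbb Q(\zeta)$.
\end{rem}

\subsection{Aligning along a Tree}

Comparing all registers with the first one would be sequential. Comparing neighbours along a line would leave products of $m$ ratios to compute, which is as hard as the problem we started from. In a binary tree, each register has at most three neighbours, and the products have only $\log m$ factors.

\begin{prop}
\label{prop:sync}
For $1\leq m\leq N^2$, the state $\ket{\Cat_m}$ is prepared exactly, with clean ancillas, by a $W$-circuit with $O(1)$ rounds, arity $K^{O(1)}$ and size $mK^{O(1)}$.
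\end{prop}

\begin{proof}
Number the registers from $1$ to $m$, and let the parent of $v\geq2$ be $\lfloor v/2\rfloor$. We prepare each register in $\ket\chi$. The state is the uniform superposition of the $\ket{\phi_{t_1}}\cdots\ket{\phi_{t_m}}$, for $(t_1,\dots,t_m)\in G^m$.

For each $v\geq2$, we use Proposition~\ref{prop:ratio} to write $r_v:=t_v/t_{\lfloor v/2\rfloor}$ in a new register. Sorting the edges by the parity of $v$ and the parity of its depth splits them into four matchings. This step therefore takes $O(1)$ rounds.

The path from $v$ to the root has at most $\log m\leq2K$ edges. With CNOT gates, we give $v$ its own copies of the ratios on this path. Their product is $\rho_v=t_v/t_1$. For all $v$ in parallel, we apply $\ket y\mapsto\ket{\rho_vy}$ to register $v$, controlled by these copies. This operation is $K$-cheap, and by Lemma~\ref{lem:fourier}(2) it turns $\ket{\phi_{t_v}}$ into $\ket{\phi_{t_1}}$. We then erase the copies.

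The map $(t_1,\dots,t_m)\mapsto(t_1,r_2,\dots,r_m)$ is a bijection of $G^m$. So the state is now $\ket{\Cat_m}$, tensored with the uniform superposition of all $(r_2,\dots,r_m)\in G^{m-1}$. Hadamard gates return the latter to $\ket{0\cdots0}$.
\end{proof}

\section{Exact Circuits of Small $T$-Depth}
\label{sec:exact}

\subsection{The Induction}

The controlled shifts of $C^\uparrow$ are additions on $K$ bits. Computing them by induction as well would multiply the depth by a constant at each stage. We avoid this by writing the catalysts in unary, so that a shift merely permutes qubits. Eigenstates of Clifford operations are used to the same effect in \cite{Kim25,XW26}.

\begin{prop}
\label{prop:induction}
Every $W_{n,g}$ has a catalytic implementation of online depth $O(1)$, offline depth $O(\log^*n)$ and size $n^{O(1)}$.
\end{prop}

\begin{proof}
Let $n\geq2$ and $K:=\max(3,\lceil\log(n+1)\rceil)$, so that $n<N$ and $K\leq2+\log n$. Let $C$ be the phase circuit of Proposition~\ref{prop:weight}(2), and let $m\leq N^2$ be its number of phase gates. The unary code of $y\in\Z_N$ is the $N$-bit string whose only $1$ is in position $y$.

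\smallskip\noindent
\emph{Online part.} In unary, $A^c$ is a permutation of $N$ qubits. Like every permutation, it is a product of two layers of disjoint swaps. To control it by two qubits, we compute their conjunction with a Toffoli gate, copy the result, apply two layers of controlled swaps, and uncompute. As $C$ has three layers, this gives a unary version of $C^\uparrow$ of size $N^{O(1)}$ and of $T$-depth at most some absolute constant $\delta_0$. By Lemma~\ref{lem:embed}, it applies $W_{n,g}$ and preserves the unary version of $\ket{\Cat_m}$.

\smallskip\noindent
\emph{Offline part.} We prepare $\ket{\Cat_m}$ by Proposition~\ref{prop:sync}, and convert each register to unary. For this, we compute the $N$ bits $[y=y_0]$ in one round, by applying $W_{K,K}$ to suitably negated copies of $y$. We then erase the copies, and erase $y$ itself, whose bits are parities of the unary code. Altogether we get a $W$-circuit $Q$ with at most $R$ rounds, arity at most $f(n):=\lfloor(2+\log n)^b\rfloor$ and size $n^{O(1)}$, for absolute constants $R$ and $b$.

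\smallskip\noindent
\emph{Induction.} Choose a constant $n_0\geq2$ such that $f(n)\leq\sqrt n$ and $f(f(n))\leq\log n$ for all $n>n_0$. For arities up to $n_0$, we use fixed circuits of NOT, CNOT and Toffoli gates, with an empty offline part. Let $\delta\geq\delta_0$ be a constant bounding their $T$-depths. We show by induction that online depth $\delta$ suffices for all $n$.

Let $n>n_0$. By the induction hypothesis and Lemma~\ref{lem:compose}(2), $Q$ has a catalytic implementation $(P',C')$ of online depth at most $R\delta$. Let $P$ be $P'$ followed by $C'$. It prepares the unary $\ket{\Cat_m}$, tensored with zeros and with the state $P'\ket{0\cdots0}$, which is not touched again. Together with the online part above, this is a catalytic implementation of $W_{n,g}$ of online depth at most $\delta_0\leq\delta$.

Let $d(n)$ and $s(n)$ be the largest offline depth and size obtained for arities at most $n$. For $n>n_0$, and some constant $b'$,
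\[d(n)\leq d(f(n))+R\delta,\qquad s(n)\leq n^{b'}s(f(n)).\]
Since $f(f(n))\leq\log n$, we get $d(n)=O(\log^*n)$. Since $f(n)\leq\sqrt n$, we get $s(n)=O(n^{2b'})$.
\end{proof}

\subsection{Reducing the Size}

Unary codes are costly, but we can afford binary ones at the last stage.

\begin{prop}
\label{prop:selfred}
For $n\geq2$, the gate $W_{n,g}$ is implemented by a $W$-circuit with $O(1)$ rounds, arity $(\log2n)^{O(1)}$ and size $n(\log2n)^{O(1)}$.
\end{prop}

\begin{proof}
Take $K$ as in the previous proof, $B$ as in Proposition~\ref{prop:weight}(1), and $m:=2(n+1)K$. We prepare $\ket{\Cat_m}$, apply $B^\uparrow$, then $W_{K,0}$, then $(B^\dagger)^\uparrow$ on the second half of the registers, and undo the preparation. Lemma~\ref{lem:embed}, applied for each $t\in G$, shows that this implements $W_{n,g}$. Each controlled shift is $K$-cheap, and those of a layer run in parallel. Proposition~\ref{prop:sync} bounds the cost of the preparation.
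\end{proof}

\begin{thm}[Removal of weight gates]
\label{thm:main}
There is a constant $\kappa\geq1$ such that the following holds. A $W$-circuit with $R$ rounds and arity at most $n$ is implemented by a Clifford+$T$ circuit of $T$-depth $O(R+\log^*n)$. In the size of this circuit, a weight gate of arity $k$ contributes $O(k(\log2k)^\kappa)$, and any other gate or qubit contributes $O(1)$.
\end{thm}

\begin{proof}
Weight gates of arity $1$ are Clifford. For $k\geq2$, apply Lemma~\ref{lem:compose}(2) and Proposition~\ref{prop:induction} to the $W$-circuit of Proposition~\ref{prop:selfred}. This gives $W_{k,g}$ a catalytic implementation of online depth $O(1)$, offline depth $O(\log^*k)$ and size $O(k(\log2k)^\kappa)$. We conclude by both parts of Lemma~\ref{lem:compose}.
\end{proof}

For the Toffoli gate, the logarithmic factors are removed by working on blocks of quickly growing length, as in \cite{CFL85,HS05}. We treat the more general comparison with a constant, which we need in Section~\ref{sec:approx}.

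\begin{thm}[Toffoli gates and comparisons]
\label{thm:toffoli}
Let $n\geq2$ and $0\leq a\leq2^n$. The map $\ket{x,z}\mapsto\ket{x,z\oplus[x\geq a]}$ on $n$-bit integers $x$ is implemented by a Clifford+$T$ circuit of $T$-depth $O(\log^*n)$ and size $O(n)$. In particular, for $a=2^n-1$, so is the Toffoli gate with $n$ controls.
\end{thm}

\begin{proof}
We may assume $a<2^n$. To an interval of bit positions we associate a pair of bits $(\mathit{eq},\mathit{gt})$, which tell whether the digits of $x$ on this interval are equal to, or greater than, those of $a$. For single positions, these pairs are computed by Clifford gates. For a block of $k$ consecutive intervals, the most significant first, they combine as
\[\mathit{eq}=\prod_{l\leq k}\mathit{eq}_l,\qquad\mathit{gt}=\bigoplus_{l\leq k}\mathit{gt}_l\prod_{l'<l}\mathit{eq}_{l'}.\]
This takes two rounds. The first computes the products of the $\mathit{eq}_l$ over all dyadic subintervals of the block. In the second, each product above has $O(\log2k)$ factors left. The total arity is $O(k\log2k)$, so by Theorem~\ref{thm:main} the block contributes $O(k(\log2k)^{\kappa+1})$ to the size.

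Set $r_0:=1$, and then $k_j:=2^{\lceil r_j^{1/(2\kappa+2)}\rceil}$ and $r_{j+1}:=r_jk_j$. Stage $j$ receives $\lceil n/r_j\rceil$ pairs, and combines them in blocks of at most $k_j$. We stop when one pair is left, add $\mathit{eq}\oplus\mathit{gt}$ to $z$, and uncompute.

Stage $j$ is only run if $r_j<n$, so it receives at most $2n/r_j$ pairs. As $(\log2k_j)^{\kappa+1}=O(\sqrt{r_j})$, it contributes $O(n/\sqrt{r_j})$ to the size. Since $r_j\geq2^j$, the total is $O(n)$. Moreover $r_{j+2}\geq2^{r_j}$ as soon as $j$ exceeds a constant, so there are $O(\log^*n)$ stages. Theorem~\ref{thm:main}, applied once to the whole circuit, gives the $T$-depth.
\end{proof}

An exact Toffoli gate with $n$ controls needs $\Omega(n)$ gates $T$ \cite{BCHK20}, so the number of $T$ gates is optimal up to a constant factor.

\subsection{Boolean Functions and Dyadic Circuits}

\begin{cor}
\label{cor:boolean}
Let $f$ be a function of $n\geq2$ bits, and $U_f:\ket{x,z}\mapsto\ket{x,z\oplus f(x)}$.
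\begin{enumerate}
\item If $f$ has a threshold circuit of depth $D$ with $s$ wires, then $U_f$ is implemented in $T$-depth $O(D+\log^*s)$ and size $s^{O(1)}$. Symmetric functions, addition and multiplication thus have $T$-depth $O(\log^*n)$ with polynomial size.
\item For any $f$ with $n'$ output bits, $U_f$ is implemented in $T$-depth $O(\log^*n)$ and size $2^n(n+n')^{O(1)}$.
\end{enumerate}
\end{cor}

\begin{proof}
The first point combines Lemma~\ref{lem:threshold} and Theorem~\ref{thm:main}. For the second, we compute the $2^n$ bits $[x=x_0]$ in one round of arity $n$. Each output bit is a parity of these. A second round uncomputes them.
\end{proof}

Completeness passes from one dyadic level to all the others in \cite{Vil24}. The corresponding statement for depth is that dyadic phases save at most an additive $\log^*$ term.

\begin{thm}[Removal of dyadic phases]
\label{thm:dyadic}
Let $C$ be a phase circuit of level $K$, with $D$ layers and size $s$. Suppose that $C$ implements a unitary $U$ with entries in $\mathbb Q(e^{i\pi/4})$. Then $U$ is implemented by a Clifford+$T$ circuit of $T$-depth $O(D+\log^*(sK))$ and size $s(K+\log s)^{O(1)}$.
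\end{thm}

\begin{proof}
After raising $K$ to $\max(K,\lceil\log s\rceil)$, the circuit has $m\leq N$ phase gates. For $t\equiv1\bmod8$, the automorphism $\zeta\mapsto\zeta^t$ fixes $U$ and the Clifford gates. It sends the matrix of $C$ to that of $C^{(t)}$, so $C^{(t)}$ implements $U$.

We run the circuit of Proposition~\ref{prop:sync}, but we start the root register in the state $8^{-1/2}\sum_{j=0}^7e^{-ij\pi/4}\ket{jN/8}$. This product state takes one $T$ gate to prepare, and it is the uniform superposition of the $\ket{\phi_t}$ with $t\equiv1\bmod8$. The ratios are still uniform in $G^{m-1}$ and independent of $t_1$. So we obtain the uniform superposition of the $\ket{\phi_t}^{\otimes m}$ with $t\equiv1\bmod8$. We apply $C^\uparrow$ and undo the preparation, which implements $U$ by Lemma~\ref{lem:embed}. Apart from one $T$ gate at each end, this is a $W$-circuit with $O(D+1)$ rounds, arity $K^{O(1)}$ and size $sK^{O(1)}$. Theorem~\ref{thm:main} concludes.
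\end{proof}

\section{Approximating Arbitrary Gates}
\label{sec:approx}

A rotation is not invariant under conjugation, so our catalysts do not apply it directly. It does reduce to a few comparisons, by oblivious amplitude amplification \cite{BCC14}. Constant-depth synthesis from wide gates is due to Vasconcelos \cite{Vas26}. We prove the version we need.

\begin{lem}
\label{lem:rotation}
Every one-qubit unitary is $\eps$-implemented by a circuit made of $O(\log(1/\eps))$ Clifford gates, $O(1)$ Toffoli gates, and $O(1)$ comparisons of an $O(\log(1/\eps))$-bit integer with a constant.
\end{lem}

\begin{proof}
By the Euler decomposition, a one-qubit unitary is a product of three diagonal unitaries and two Hadamard gates. Errors add up, so it suffices to treat $\ket x\mapsto e^{i\theta_x}\ket x$. We use a register $w$ of $b:=\lceil\log(1/\eps)\rceil+4$ ancillas.

Fix $x\in\{0,1\}$. Let $n_0$ and $n_1$ be integers nearest to $2^{b-2}(1+\cos\theta_x)$ and $2^{b-2}(1+\sin\theta_x)$. Let $n_2:=2^{b-1}-n_0$ and $n_3:=2^{b-1}-n_1$. Cut $\{0,\dots,2^b-1\}$ into consecutive intervals of lengths $n_0,n_1,n_2,n_3$, and let $q_x(w)\in\{0,1,2,3\}$ be the index of the interval containing $w$. Then
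\[\mu_x:=2^{-b}\sum_wi^{q_x(w)}=2^{-b}\big(n_0-n_2+i(n_1-n_3)\big)\]
is within $\eta:=2^{1-b}$ of $e^{i\theta_x}/2$.

The number $q_x(w)$ is a sum of three bits of the form $[w\geq a]$. The gate $\Delta:\ket{x,w}\mapsto i^{q_x(w)}\ket{x,w}$ is hence made of $O(1)$ comparisons, Toffoli gates and Clifford gates. The reflection $Z_0:=2\ket{0^b}\!\bra{0^b}-I$ is the comparison $[w\geq1]$ with target $\ket-$. Let $V:=H^{\otimes b}\Delta H^{\otimes b}$. For fixed $x$, it acts on $w$ as a unitary $V_x$ with $\bra{0^b}V_x\ket{0^b}=\mu_x$. Expanding the two reflections gives
\[-V_xZ_0V_x^\dagger Z_0V_x\ket{0^b}=2\mu_x\ket{0^b}+(1-4|\mu_x|^2)\,V_x\ket{0^b}.\]
This vector is within $2\eta+6\eta\leq\eps$ of $e^{i\theta_x}\ket{0^b}$. The circuit does not change $x$, so the bound extends to superpositions. The global sign is the Clifford circuit $(XZ)^2$.
\end{proof}

\begin{thm}[Rotations]
\label{thm:rotation}
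Every one-qubit unitary is $\eps$-implemented by a Clifford+$T$ circuit of $T$-depth $O(\log^*(1/\eps))$ and size $O(\log(1/\eps))$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:toffoli} to the comparisons of Lemma~\ref{lem:rotation}.
\end{proof}

Here too, the number of $T$ gates is optimal in the worst case, up to a constant factor \cite{BCHK20}.

\begin{thm}[Additive overhead]
\label{thm:compile}
Let $C$ be a circuit of size $s$ made of Clifford circuits separated by $D$ layers, each consisting of arbitrary one- and two-qubit gates and of weight gates, on disjoint qubits. Then $C$ is $\eps$-implemented by a Clifford+$T$ circuit of $T$-depth $O(D+\log^*(s/\eps))$ and size $s\,(\log(s/\eps))^{O(1)}$.
\end{thm}

\begin{proof}
A two-qubit gate is a product of $O(1)$ one-qubit gates and CNOT gates. We replace each one-qubit gate with the circuit of Lemma~\ref{lem:rotation}, on its own ancillas, and with an error of order $\eps/s$ small enough for the errors to sum to at most $\eps$. By Lemma~\ref{lem:threshold}, each comparison takes $O(1)$ rounds and size $(\log(s/\eps))^{O(1)}$. We get a $W$-circuit with $O(D)$ rounds, which Theorem~\ref{thm:main} implements with no further error.
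\end{proof}

Level $\ell$ of Parham's magic hierarchy \cite{Par25} consists of the circuits that alternate $\ell$ times between Clifford circuits and circuits of two-qubit gates of some fixed depth. The class $\mathsf{QAC}^0_f$ consists of the constant-depth circuits of one-qubit gates, wide Toffoli gates and fan-out gates. In the next statement, the constants depend on these fixed depths.

\begin{cor}
\begin{enumerate}
\item A circuit of size $s$ at level $\ell$ of the magic hierarchy is $\eps$-implemented in $T$-depth $O(\ell+\log^*(s/\eps))$.
\item A $\mathsf{QAC}^0_f$ circuit of size $n^{O(1)}$ is $\eps$-implemented in $T$-depth $O(\log^*(n/\eps))$, with size polynomial in $n$ and $\log(1/\eps)$.
\item Every $n$-qubit state can be prepared to error $\eps$ in $T$-depth $O(\log^*(n/\eps))$.
\end{enumerate}
\end{cor}

\begin{proof}
Fan-out is a Clifford circuit, so the first two points are instances of Theorem~\ref{thm:compile}. For the third, every $n$-qubit state is prepared with clean ancillas by a $\mathsf{QAC}^0_f$ circuit of size $2^{O(n)}$ \cite{Ros21}.
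\end{proof}

The second point covers the quantum part of Shor's factoring algorithm, in its parallel form \cite{CW00,HS05}. Theorem~\ref{thm:compile} applies in the same way to the constant-depth circuits for general unitaries of Nehoran, Slote and Yuen \cite{NSY26}.

\section{Conclusion and Discussion}

We have lowered the $T$-depth of exact Toffoli gates from $O(\log n)$ to $O(\log^*n)$, and that of rotations from $O(\log\log(1/\eps))$ to $O(\log^*(1/\eps))$, while keeping the optimal order for the number of $T$ gates. The circuits behind Theorem~\ref{thm:toffoli} use $T$ gates only inside ordinary Toffoli gates. So Clifford gates reduce the Toffoli depth of a conjunction far below the $\log n$ that classical reversible circuits require. The gain concerns the non-Clifford layers alone, since a light-cone argument keeps the total depth of a conjunction at $\Omega(\log n)$. Our constants are large, and we make no claim about practical sizes.

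Whether the $T$-depth can be made constant remains open, and our results constrain both possible answers. A lower bound for a Boolean function of $n$ bits, with unlimited ancillas, cannot grow faster than $\log^*n$. In particular, no argument that lets the algebraic degree grow by a constant factor per layer can apply to general Clifford+$T$ circuits. In the other direction, very large circuits would be enough. Suppose that the Toffoli gate with $k$ controls had constant $T$-depth, with a size bounded by a tower of exponentials in $k$ of fixed height. The same would hold for weight gates, by the proof of Corollary~\ref{cor:boolean}(2). A fixed number of applications of Proposition~\ref{prop:selfred} would then make the size near-linear, and the $\log^*$ terms would disappear from the results on weight gates and rotations.

The induction comes from a single place: measuring the ratio of two labels of level $K$ uses weight gates of arity $K^{O(1)}$. It would be interesting to know whether that measurement can be done in constant $T$-depth, or whether each exponential really costs a new layer. We also leave open the case of dirty ancillas, the other half of Kim's question.

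\end{document}
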